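\documentclass[reqno,11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem*{question}{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ext}{Ext}

\title{Polynomial-time convergence of Thurston's algorithm for post-critically finite polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the speed of Thurston's pullback iteration for a polynomial of degree $d$ with $n$ finite post-critical points. We show that $(n\log_2d)^A$ steps, with $A$ an absolute constant, either halve the distance to the fixed point or reduce it by one, and that every Thurston eigenvalue satisfies $|\lambda|\le1-(n\log_2d)^{-A}$. As a consequence, the spider algorithm computes a centre of the Mandelbrot set from its external angle in polynomial time. We also show that quadratic rational maps can have Thurston eigenvalues exponentially close to the unit circle.
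\end{abstract}

\section{Introduction}

Let $f\colon\C\to\C$ be a polynomial of degree $d\ge2$ whose post-critical set $P\subset\C$ is finite, with $n=|P|\ge3$. Thurston's pullback map $\sigma_f$ acts on the Teichm\"uller space $\T_f$ of the sphere marked at $P\cup\{\infty\}$, and all its orbits converge to the point $\star$ which represents $f$ \cite{DH}. Iterating $\sigma_f$ therefore recovers the coefficients of $f$ from its combinatorics. For unicritical polynomials this is the \emph{spider algorithm} of Hubbard and Schleicher \cite{HS}. The eventual rate of convergence is set by the eigenvalues of $d_\star\sigma_f$, the \emph{Thurston eigenvalues}. Definitions are recalled in Section~\ref{Sback}.

Buff, Epstein and Koch proved that $\frac1{4d}<|\lambda|<1$ for the Thurston eigenvalues of $z^d+c$ with periodic critical point \cite{BEK}, and Bennett and Krieger obtained a uniform lower bound along a degenerating sequence of quadratic rational maps \cite{BK}. The speed of the algorithm depends instead on the distance from the unit circle. Here the proof of convergence, which rests on compactness, gives no estimate, and the decision procedure of \cite{BBY} comes with no polynomial bound. Belk, Lanier, Margalit and Winarski ask for the global rate of contraction of a combinatorial analogue of $\sigma_f$, and leave the computation of coefficients to the spider algorithm \cite[Section~1]{BLMW}. Exponential contraction of combinatorial models is known for one polynomial at a time, by Nekrashevych in the hyperbolic case \cite{Nek} and by Wang and Zhang for curves in general \cite{WZ}. For $\sigma_f$ itself, we know of no earlier answer to the following question, even in degree two.

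\begin{question}
Is the number of steps taken by Thurston's algorithm for a polynomial bounded by a power of $n$? In particular, does the spider algorithm run in polynomial time?
\end{question}

We show that the answer is yes. The simplest case to state concerns the Mandelbrot set, whose centres of period $n$ are roots of a polynomial of degree $2^{n-1}$.

\begin{theorem}\label{thm:alg}
Given an angle $\theta$ of period $n$ under doubling and an integer $m\ge1$, one can compute to within $2^{-m}$ the centre of the hyperbolic component at whose root the parameter ray of angle $\theta$ lands, with a number of bit operations polynomial in $n$ and $m$.
\end{theorem}

Theorem~\ref{thm:alg} follows from our main result, which holds in every degree and does not assume that $f$ is hyperbolic. Write $\dist$ for the Teichm\"uller distance.

\begin{theorem}\label{thm:main}
There is an absolute constant $A$ with the following property. Let $f$ be a post-critically finite polynomial of degree $d\ge2$ with $n\ge3$ finite post-critical points, and put $s=n\log_2d$. Then
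\begin{enumerate}
\item[(i)] for every integer $N\ge s^A$ and every $\tau\in\T_f$,
\[
\dist(\sigma_f^N\tau,\star)\le\max\bigl\{\dist(\tau,\star)-1,\ \tfrac12\dist(\tau,\star)\bigr\};
\]
\item[(ii)] every Thurston eigenvalue $\lambda$ of $f$ satisfies $|\lambda|\le1-s^{-A}$.
\end{enumerate}
\end{theorem}

Thus an orbit starting at distance $R$ is within $2^{-m}$ of $\star$ after $O(s^A(R+m))$ steps. A power of $n$ is needed in (i); see Remark~\ref{rem:lower}. The theorem does not extend to rational maps, even in a compact part of moduli space.

\begin{proposition}\label{prop:rat}
There is a convergent sequence of post-critically finite, non-Latt\`es quadratic rational maps $h_k$ such that $h_k$ has $k+3$ post-critical points and a Thurston eigenvalue with $|\lambda-i|=O(k2^{-k})$.
\end{proposition}

{\bf Strategy of the proof.} Bennett and Krieger \cite{BK} read the pullback backwards, through Koch's map on moduli \cite{Koch}, whose derivative is built from the numbers $f'(z_j)$ along the post-critical orbit. These factors may degenerate one at a time, and the point is to show that the degeneration is compensated along the orbit. Similar factors appear in our first step, along a whole orbit of $\sigma_f$ rather than at its fixed point. Koebe's theorem bounds each factor below by the ratio of two consecutive scales of the marked configuration, so a small factor forces a smaller scale one step earlier. If no smaller scale occurs, a long composition is univalent near a cluster of marked points, and we obtain a long chain of curves mapping to each other with degree one. Counting closed geodesics shows that such chains have polynomial length. Hence orbits stop degenerating after polynomially many steps (Section~\ref{Sgeom}). This is a quantitative form of the control of short curves in \cite{DH}.

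For a polynomial, an arc from a marked point to $\infty$ lifts to another such arc, as in \cite{HS}. We use these arcs to show that an iterate of $\sigma_f$ maps a large ball about $\star$ into a ball of radius $O(\log s)$. A Schwarz lemma, in the spirit of Earle and Hamilton \cite{EH}, turns this into contraction by a factor $1-s^{-O(1)}$ (Section~\ref{Sgap}). Theorem~\ref{thm:alg} is proved in Section~\ref{Salg}. Proposition~\ref{prop:rat} is proved in Section~\ref{Srat} by the method of \cite{BK} itself: we compute a characteristic polynomial from the inverse map on moduli, cancel two degenerating factors, and apply Rouch\'e's theorem. \\

{\bf Further questions.} The constant $A$ is effective but large, and we do not know its best value. We count bit operations only for periodic angles in degree two. It would be interesting to know which families of rational maps, other than polynomials, satisfy a polynomial bound.

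\section{The Thurston pullback and its coordinates}\label{Sback}

In this section we fix notation and recall the geometry that we need. Until Section~\ref{Srat}, $f,d,P,n,s$ are as in Theorem~\ref{thm:main}, and $\sigma=\sigma_f$. The letter $C$ denotes an absolute constant which may change from line to line. Since $s\ge3$, constant factors can be absorbed into powers of $s$.

\subsection{The Thurston pullback map}

A point $\tau\in\T_f$ is the class of a quasiconformal homeomorphism $\phi\colon\C\to\C$, up to isotopy relative to $P$ and post-composition by affine maps. The class of the identity is $\star$, and $\dist$ is half the logarithm of the least dilatation. If $\phi\circ f\circ\psi^{-1}$ is a polynomial, then $\sigma[\phi]=[\psi]$. The map $\sigma$ is holomorphic, fixes $\star$, and does not increase distances \cite{DH}.

Give $X_\tau=\C\setminus\phi(P)$ its hyperbolic metric, of curvature $-1$ and area $2\pi(n-1)$, and write $X=X_\star$. For a closed curve $\gamma$ in $X$, let $\ell_\tau(\gamma)$ be the infimum of lengths in the free homotopy class of $\phi(\gamma)$, and let $\Ext_\tau(\gamma)$ be its extremal length. We call $\gamma$ \emph{essential} if $\ell_\tau(\gamma)>0$. The core curve of an annulus of modulus $\mu$ in $X_\tau$ has $\ell_\tau\le\pi/\mu$. We use three known results.

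\begin{theorem}\label{thm:known}
Let $\tau,\tau'\in\T_f$.
\begin{enumerate}
\item[(a)] \textup{(Wolpert \cite{Wol})} $\ell_\tau(\gamma)\le e^{2\dist(\tau,\tau')}\ell_{\tau'}(\gamma)$ for every closed curve $\gamma$.
\item[(b)] \textup{(Kerckhoff \cite{Ker})} $e^{2\dist(\tau,\tau')}=\sup\Ext_\tau(\gamma)/\Ext_{\tau'}(\gamma)$, over essential simple closed curves.
\item[(c)] \textup{(Krushkal \cite{Kru}; see also \cite{Miy})} The function $\log\tanh\dist(\tau,\cdot)$ is plurisubharmonic.
\end{enumerate}
\end{theorem}

The map $f\colon f^{-1}(X)\to X$ is a covering, and $f^{-1}(X)$ is a proper subset of $X$. Lifting homotopies and applying the Schwarz lemma gives
\begin{equation}\label{eq:strict}
\ell_\star(\gamma)<\ell_\star(f\circ\gamma)\quad\text{for every closed curve $\gamma\subset f^{-1}(X)$ which is essential in $X$.}
\end{equation}

\subsection{Thick surfaces}

The following facts are standard \cite[Chapter~4]{Bus}. The cusp neighbourhoods of $X_\tau$ bounded by horocycles of length $1$ are embedded and disjoint; we call their complement the \emph{core}. Every closed geodesic meets the core. A simple closed geodesic lies in it, and a simple geodesic between two cusps leaves it only along its two terminal rays. Primitive closed geodesics of length $\ell\le1$ are simple and disjoint, so there are at most $n-2$ of them, and each has a collar of modulus at least $2/\ell$.

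For $0<\varepsilon\le\frac14$, call $\tau$ \emph{$\varepsilon$-thick} if all closed geodesics of $X_\tau$ have length at least $2\varepsilon$. The injectivity radius is then at least $\varepsilon$ on the core. By comparing areas,
\begin{equation}\label{eq:net}
\text{a $2\varepsilon$-separated subset of the core has at most $2n/\varepsilon^2$ points.}
\end{equation}
Let $\Delta(\tau)$ be the logarithm of the ratio of the largest to the smallest Euclidean distance between distinct points of $\phi(P)$.

\begin{lemma}\label{lem:thick}
Every $\tau$ is $\frac1{\Delta(\tau)+4}$-thick. If $\tau$ is $\varepsilon$-thick, then $\Delta(\tau)\le1+10n/\varepsilon$.
\end{lemma}

\begin{proof}
The collar of a simple geodesic of length $\ell\le1$ separates two marked points $x,x'$ from a third point $x''$ and $\infty$. By Teichm\"uller's module theorem \cite[Chapter~4]{Ahl}, its modulus is at most
\[
\frac1{2\pi}\log\Bigl(16+16\frac{|x''-x|}{|x'-x|}\Bigr)\le\frac{\Delta+4}{2\pi}.
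\]
So $\ell\ge4\pi/(\Delta+4)$, which gives the first claim. For the second, let $x$ belong to a closest pair and order the other marked points by their distance from $x$. If $\Delta>\log2$, two consecutive distances bound an essential round annulus of modulus at least $(\Delta-\log2)/(2\pi n)$. Hence $2\varepsilon\le2\pi^2n/(\Delta-\log2)$.
\end{proof}

\subsection{The inverse map on moduli}\label{SSinv}

Fix $\tau$, and choose representatives $\phi_k$ of $\tau_k=\sigma^k\tau$ such that each $f_k=\phi_{k-1}\circ f\circ\phi_k^{-1}$ is a polynomial. Put $Z_k=\phi_k(P)$. The critical values of $f_k$ lie in $Z_{k-1}$, and
\begin{equation}\label{eq:koch}
f_k(\phi_k(a))=\phi_{k-1}(f(a)),\qquad a\in P.
\end{equation}
These equations express $Z_{k-1}$ algebraically in terms of $Z_k$ and $f_k$; they define Koch's correspondence on moduli space \cite{Koch}. When they are differentiated, the coefficient of the variation of $\phi_k(a)$ is $f_k'(\phi_k(a))$. These are the factors that we need to control.

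Normalise $Z_0$ to have diameter $1$ and to contain $0$. If $Z_{k-1}\subset\overline\D$, then $E_k=f_k^{-1}(\overline\D)$ is a continuum containing $Z_k$. We normalise $\phi_k$ so that $E_k$ has diameter $1$ and contains $0$; then $Z_k\subset\overline\D$, and we may continue. Let $e^{-m_k(a)}$ be the distance from $\phi_k(a)$ to the rest of $Z_k$, and put $M_k=\max_am_k(a)$. Then
\[
m_k(a)\ge0,\qquad M_0=\Delta(\tau),\qquad\Delta(\tau_k)\le M_k.
\]
Set $B=6d^2$ and $b=\log(4B)$.

\begin{lemma}\label{lem:koebe}
Let $k\ge1$, $a\in P$ and $x=\phi_k(a)$, and let $\nu$ be the local degree of $f$ at $a$.
\begin{enumerate}
\item[(a)] On the disc $D(x,1/B)$ we have $|f_k'|\le4B$ and $|f_k''|\le3B^2$.
\item[(b)] $m_k(a)\le m_{k-1}(f(a))/\nu+b$. In particular, $M_k\le\Delta(\tau)+kb$.
\item[(c)] If $\nu=1$, then $|f_k'(x)|\ge\frac14\exp\bigl(m_k(a)-m_{k-1}(f(a))\bigr)$.
\end{enumerate}
\end{lemma}

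\begin{proof}
Pommerenke \cite{Pom} proved that $\sup_E|p'|\le\frac e2d^2\sup_E|p|/\operatorname{cap}E$ for a continuum $E$ and a polynomial $p$ of degree at most $d$. Since $\operatorname{cap}E_k\ge\frac14$, repeated application gives $|f_k^{(j)}|\le B^j$ on $E_k$. Taylor's formula gives (a).

Let $y=f_k(x)$ and $r=e^{-m_{k-1}(f(a))}$. The disc $D(y,r)$ meets $Z_{k-1}$ only at $y$. On the component $U$ of its preimage containing $x$ we therefore have $f_k=y+h^\nu$, with $h\colon U\to D(0,r^{1/\nu})$ conformal. By \eqref{eq:koch}, $U\cap Z_k=\{x\}$. Koebe's one-quarter theorem gives $e^{-m_k(a)}\ge r^{1/\nu}/(4|h'(x)|)$. As $|h'(x)|=|f_k^{(\nu)}(x)/\nu!|^{1/\nu}\le B$, both (b) and (c) follow.
\end{proof}

\section{Geometry of the post-critical set}\label{Sgeom}

The aim of this section is the following proposition.

\begin{proposition}\label{prop:thick}
If $R\ge1$ and $\dist(\tau,\star)\le R$, then $\Delta(\sigma^k\tau)\le(sR)^C$ for all $k\ge(sR)^C$.
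\end{proposition}

A \emph{Levy chain} of length $T$ is a sequence $\gamma_1,\dots,\gamma_T$ of essential simple closed curves in $X$ such that $f$ maps $\gamma_j$ homeomorphically onto $\gamma_{j+1}$ for $j<T$. We first show that persistent clusters produce Levy chains, and then bound the length of these chains.

\subsection{Derivatives along a cluster}

\begin{lemma}\label{lem:cluster}
Let $R\ge0$ and $T\ge n$, and suppose that no Levy chain of length $T$ has $\ell_\star(\gamma_T)\le e^{2R}$. If $\dist(\tau,\star)\le R$, then for all $k\ge0$,
\[
M_k\le\max\bigl\{12Tb,\ (4/5)^{\lfloor k/T\rfloor}(\Delta(\tau)+Tb)\bigr\}.
\]
\end{lemma}

\begin{proof}
For $k<T$ this follows from Lemma~\ref{lem:koebe}(b). By induction, it suffices to show for $k\ge T$ that $M_k\le\max\{12Tb,\frac45\max_{1\le j\le T}M_{k-j}\}$. Suppose not, and write $M=M_k=m_k(a)$. Then $M>12Tb$, and $M_{k-j}\le\frac54M$ for $1\le j\le T$. Put
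\[
a_j=f^j(a),\qquad x_j=\phi_{k-j}(a_j),\qquad F_j=\phi_{k-j}\circ f^j\circ\phi_k^{-1}=f_{k-j+1}\circ\dots\circ f_k.
\]
By Lemma~\ref{lem:koebe}(b), $m_{k-j}(a_j)\ge M-jb$. If some $a_j$ with $j<T$ were critical, the same inequality would give $M-jb\le\frac58M+b$, contradicting $M>12Tb$. So Lemma~\ref{lem:koebe}(c) applies, and
\[
|f_{k-j}'(x_j)|\ge\tfrac14e^{-M/4-Tb},\qquad0\le j<T.
\]
By Lemma~\ref{lem:koebe}(a), on the disc about $x_j$ of radius $e^{-M/4-(T+2)b}$ we have $|f_{k-j}'-f_{k-j}'(x_j)|<|f_{k-j}'(x_j)|$. Thus $f_{k-j}$ is injective on this disc, and it is $e^b$-Lipschitz there. Since $M/4>(2T+1)b$, it follows inductively that $F_1,\dots,F_T$ are injective on $D=D(x_0,e^{-M/2})$.

The disc $D$ contains a point $x'\in Z_k$ with $|x'-x_0|=e^{-M}$, and at most $n$ points of $F_T^{-1}(Z_{k-T})$. So $\{e^{-M}<|z-x_0|<e^{-M/2}\}$ contains a concentric annulus $\mathcal A$ which avoids these points and has modulus at least $M/(4\pi n)$. This is at least $\pi$, because $M>12n\log96$. Let $V$ be the disc bounded by the core circle of $\mathcal A$.

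For $1\le j\le T$, the annulus $F_j(\mathcal A)$ avoids $Z_{k-j}$, and $F_j(V)$ contains the two marked points $F_j(x_0)$ and $F_j(x')$. It cannot contain all of $Z_{k-j}$: its preimage under $f_{k-j+1}$ would then be connected, whereas $F_{j-1}(V)$ is a component mapping with degree one. Hence the curves $\gamma_j=\phi_{k-j}^{-1}(\partial F_j(V))$ form a Levy chain of length $T$. Finally $\ell_{\tau_{k-T}}(\gamma_T)\le1$, so $\ell_\star(\gamma_T)\le e^{2R}$ by Theorem~\ref{thm:known}(a). This contradicts the hypothesis.
\end{proof}

\begin{corollary}\label{cor:sep}
$\Delta(\star)\le12nb$. In particular, $\star$ is $\varepsilon$-thick with $\varepsilon=1/(12nb+4)\ge1/(Cs)$.
\end{corollary}

\begin{proof}
By \eqref{eq:strict}, a Levy chain of length $n$ with $\ell_\star(\gamma_n)\le1$ would give $n$ distinct simple closed geodesics of length at most $1$, which is impossible. Apply Lemma~\ref{lem:cluster} with $\tau=\star$, $R=0$ and $T=n$, and let $k\to\infty$. Then use Lemma~\ref{lem:thick}.
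\end{proof}

\subsection{Expansion in polynomial time}

For the rest of this section, $\varepsilon$ is as in Corollary~\ref{cor:sep}. The comparison of hyperbolic metrics in the next proof is classical; see \cite[Chapter~2]{McM}.

\begin{lemma}\label{lem:exp}
There are an integer $N_0$ with $n\le N_0\le s^C$ and a number $\delta\in[s^{-C},1)$ such that, in the hyperbolic metric of $X$,
\[
\|Df^{N_0}(z)\|\ge(1-\delta)^{-1}\quad\text{whenever $f^{N_0}(z)$ lies in the core of $X$.}
\]
\end{lemma}

\begin{proof}
Put $L=4+4\log(7n/\varepsilon)$, $N_0=\lceil2ne^{2L+2}\varepsilon^{-4}\rceil$ and $\delta=\frac13e^{-2(L+2)}$.

\emph{Step 1: a point $z$ with injectivity radius at least $\varepsilon/2$ lies on an essential loop of length at most $L$.} Suppose not, and lift $z$ to the upper half-plane. The non-trivial deck transformations which move this lift by at most $L/2$ are parabolic. They share a fixed point, for if $g,h$ are parabolic with different fixed points, then $gh$ or $gh^{-1}$ is hyperbolic. So we may assume that $z$ lifts to $i$ and that these transformations are horizontal translations, necessarily by at least $\varepsilon$. The rectangle $(0,\varepsilon)\times(e^{1-L/4},1)$ lies within $L/4$ of $i$, so it embeds in $X$. Its area is $7n-\varepsilon$, which exceeds the area of $X$.

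\emph{Step 2: $X$ has at most $N_0$ closed geodesics of length at most $2L$, primitive or not.} Take a maximal $2\varepsilon$-separated subset of the core. Each such geodesic is homotopic to a loop of length at most $2L+1$ based at a point of this set. By comparing areas in the universal cover, each base point carries at most $e^{2L+2}/\varepsilon^2$ classes of such loops. Now use \eqref{eq:net}.

\emph{Step 3.} Let $X'=f^{-N_0}(X)$, let $f^{N_0}(z)$ lie in the core, and let $t$ be the distance in $X$ from $z$ to $X\setminus X'$. We claim that $t\le L+2$. Otherwise, by the Schwarz lemma, the hyperbolic densities satisfy $\rho_{X'}\le\coth(1)\rho_X\le2\rho_X$ within distance $L$ of $z$. As $f^{N_0}\colon X'\to X$ is a covering, a non-trivial loop at $z$ of length $l\le L$ maps to a non-trivial loop of length at most $2l$. So the injectivity radius at $z$ is at least $\varepsilon/2$, and Step 1 gives an essential loop $\gamma$ at $z$ of length at most $L$. By \eqref{eq:strict},
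\[
0<\ell_\star(\gamma)<\ell_\star(f\circ\gamma)<\dots<\ell_\star(f^{N_0}\circ\gamma)\le2L,
\]
contradicting Step 2.

Finally, lift to the universal cover of $X$ and compare $X'$ with the disc punctured at one point at distance $t$ from $z$. With $u=\log\coth(t/2)\ge2e^{-t}$, this gives
\[
\|Df^{N_0}(z)\|=\frac{\rho_{X'}(z)}{\rho_X(z)}\ge\frac{\sinh u}u\ge1+\tfrac23e^{-2t}\ge\frac1{1-\delta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:thick}]
In a Levy chain, the geodesic homotopic to $\gamma_{j+N_0}$ is simple, so it lies in the core. Lifting it gives $\ell_\star(\gamma_j)\le(1-\delta)\ell_\star(\gamma_{j+N_0})$. Since $\ell_\star(\gamma_1)\ge2\varepsilon$, the hypothesis of Lemma~\ref{lem:cluster} holds with
\[
T=1+N_0\bigl\lceil\delta^{-1}\log(e^{2R}/\varepsilon)\bigr\rceil\le(sR)^C.
\]
By Theorem~\ref{thm:known}(a) and Lemma~\ref{lem:thick}, $\Delta(\tau)\le1+10ne^{2R}/\varepsilon$. Lemma~\ref{lem:cluster} therefore gives $\Delta(\tau_k)\le M_k\le12Tb$ for all $k\ge CT(R+\log s)$.
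\end{proof}

\section{Existence of a polynomial gap}\label{Sgap}

In this section we find a marking which is short both at $\star$ and at $\sigma^N\tau$, deduce that these points are close, and prove Theorem~\ref{thm:main}.

\subsection{Lifting spiders}

A \emph{leg} at $a\in P$ is a simple arc in $X$ from $a$ to $\infty$. A \emph{spider} is a family of $n$ disjoint legs, one at each point of $P$. For a leg $\alpha$, let $\ell_\tau(\alpha)$ be the length of the part of its geodesic representative in the core of $X_\tau$. For a spider $S$, let $\ell_\tau(S)$ be the maximum over its legs.

The boundary $\hat\alpha$ of a neighbourhood of $\alpha\cup\{a,\infty\}$ bounds a pair of pants with two cusps. Normalise its parabolic generators to be $z\mapsto z+1$ and $z\mapsto z/(1-uz)$, with $u>4$. Then $\ell_\tau(\alpha)=\log u$, and the trace of their product gives $u-2=2\cosh(\ell_\tau(\hat\alpha)/2)$. Hence
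\begin{equation}\label{eq:pants}
\tfrac12\ell_\tau(\hat\alpha)\le\ell_\tau(\alpha)\le\tfrac12\ell_\tau(\hat\alpha)+\log4.
\end{equation}

\begin{lemma}\label{lem:short}
If $\tau$ is $\varepsilon$-thick, there is a spider with $\ell_\tau(S)\le4n/\varepsilon$.
\end{lemma}

\begin{proof}
Let $U$ be the cusp neighbourhood of $\infty$. For each $a$, take a shortest path from $U$ to the cusp neighbourhood of $a$, and extend it to a complete geodesic. Outside $U$, arc length along this geodesic equals the distance to $U$, so it is simple. Two such geodesics cannot cross, since a crossing would produce a shortest path with a corner. So they form a spider. Points spaced $2\varepsilon$ apart along the core part of a leg are $2\varepsilon$-separated in $X_\tau$, and the bound follows from \eqref{eq:net}.
\end{proof}

A \emph{lift} of a spider $S$ is obtained by choosing, for each $a\in P$, a lift starting at $a$ of the leg of $S$ at $f(a)$. The chosen arcs are disjoint. They end at $\infty$ because $f$ is a polynomial, so they form a spider.

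\begin{lemma}\label{lem:lift}
Let $S_j$ be obtained from $S$ by $j$ successive lifts. Then, for every $\tau$,
\[
\ell_{\sigma^j\tau}(S_j)\le\ell_\tau(S)+2j\log d,\qquad\ell_\star(S_{N_0})\le(1-\delta)\ell_\star(S)+2N_0\log d.
\]
\end{lemma}

\begin{proof}
Lifting respects isotopy, so we may take the legs of $S$ to be geodesic in $X_\tau$. Put $F=\phi_0\circ f^j\circ\phi_j^{-1}$ and $Y=F^{-1}(X_\tau)$. Then $F\colon Y\to X_\tau$ is a local isometry, and the inclusion $Y\subset X_{\tau_j}$ does not increase lengths.

Let $\alpha'$ be a leg of $S_j$, lying over the leg $\alpha$. Cut $\alpha$ at the two horocycles of small length $\eta$, leaving a middle arc of length $\ell_\tau(\alpha)+2\log(1/\eta)$. The two remaining rays lift into cusp neighbourhoods of $Y$ bounded by horocycles of length at most $d^j\eta$. Each point of such a neighbourhood lies on a loop around the cusp of length at most $d^j\eta$. It therefore lies in the cusp neighbourhood of $X_{\tau_j}$ bounded by the horocycle of length $\eta'=2\sinh(d^j\eta/2)$. The lifted middle arc joins these two neighbourhoods in the class of $\alpha'$, so
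\[
\ell_{\tau_j}(\alpha')+2\log(1/\eta')\le\ell_\tau(\alpha)+2\log(1/\eta).
\]
Letting $\eta\to0$ gives the first inequality. When $\tau=\star$ and $j=N_0$, Lemma~\ref{lem:exp} shows that the lift of the core part of $\alpha$ has length at most $(1-\delta)\ell_\star(\alpha)$. This gives the second.
\end{proof}

\subsection{Comparing two surfaces}

For a fixed surface, estimates of the following kind are well known; see Choi and Rafi \cite{CR}. We need the dependence on $n$.

\begin{lemma}\label{lem:compare}
Suppose $\tau,\tau'$ are $\varepsilon$-thick, $L\ge1$, and some spider $S$ has $\ell_\tau(S)\le L$ and $\ell_{\tau'}(S)\le L$. Then $\dist(\tau,\tau')\le C\log(nL/\varepsilon)$.
\end{lemma}

\begin{proof}
Let $\gamma$ be an essential simple closed curve and $I$ its geometric intersection number with $S$. Geodesic representatives realise $I$ in either metric. In the core of $X_{\tau'}$, two transverse geodesic segments shorter than $\varepsilon$ meet at most once. Cutting $\gamma$ and the legs into such segments gives $I\le4nL\varepsilon^{-2}\ell_{\tau'}(\gamma)$.

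Cutting the core of $X_\tau$ along $S$ leaves a closed disc of perimeter at most $2nL+n+1\le4nL$. The geodesic $\gamma$ is cut into $I$ arcs, each of which can be pushed into the boundary of this disc. Hence
\[
\ell_\tau(\gamma)\le4nLI\le16n^2L^2\varepsilon^{-2}\ell_{\tau'}(\gamma).
\]

Using the hyperbolic metric as a test metric, $\Ext_{\tau'}(\gamma)\ge\ell_{\tau'}(\gamma)^2/(2\pi n)$. On the other hand, $\Ext_\tau(\gamma)$ is the square of the length of $\gamma$ in the flat metric of its Jenkins--Strebel differential $q$, normalised to have area $1$. The mean value inequality on an embedded disc of radius $\varepsilon$ gives $|q|\le\varepsilon^{-2}\rho_{X_\tau}^2$ on the core. So $\Ext_\tau(\gamma)\le\varepsilon^{-2}\ell_\tau(\gamma)^2$. Theorem~\ref{thm:known}(b) now gives $e^{2\dist(\tau,\tau')}\le512\pi n^5L^4\varepsilon^{-6}$.
\end{proof}

\subsection{Bounding the eigenvalues}

\begin{proposition}\label{prop:absorb}
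There is an absolute constant $C_0$ such that, if $R\ge1$ and $\dist(\tau,\star)\le R$, then
\[
\dist(\sigma^N\tau,\star)\le C_0\log(sR)\quad\text{for all }N\ge(sR)^{C_0}.
\]
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:thick}, Corollary~\ref{cor:sep} and Lemma~\ref{lem:thick}, there are $k\le(sR)^C$ and $\varepsilon\ge(sR)^{-C}$ such that $\star$ and all of $\tau_k,\tau_{k+1},\dots$ are $\varepsilon$-thick. Choose a spider $S$ with $\ell_{\tau_k}(S)\le4n/\varepsilon$. By \eqref{eq:pants} and Theorem~\ref{thm:known}(a), $\ell_\star(S)\le L_0:=4ne^{2R}/\varepsilon+2$. Lift $S$ a total of $j=N_0\lceil\delta^{-1}\log L_0\rceil\le(sR)^C$ times. Lemma~\ref{lem:lift} gives
\[
\ell_\star(S_j)\le1+2\delta^{-1}N_0\log d,\qquad\ell_{\tau_{k+j}}(S_j)\le4n/\varepsilon+2j\log d.
\]
Both bounds are at most $(sR)^C$, so $\dist(\tau_{k+j},\star)\le C\log(sR)$ by Lemma~\ref{lem:compare}. Further iteration does not increase this distance.
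\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $R=C_1s$ and $r=C_0\log(sR)$, where the absolute constant $C_1$ is so large that $r+1\le R$. Put $N_1=\lceil(sR)^{C_0}\rceil$ and
\[
\vartheta=\frac{\tanh r}{\tanh R}\le\frac{\tanh r}{\tanh(r+1)}\le1-e^{-2(r+1)}.
\]
Every point of $\T_f$ lies on a holomorphic Teichm\"uller disc $\iota\colon\D\to\T_f$ with $\tanh\dist(\iota(t),\star)=|t|$. By Theorem~\ref{thm:known}(c), the function
\[
\log\tanh\dist(\sigma^{N_1}\iota(t),\star)-\log|t|
\]
is subharmonic on $\D\setminus\{0\}$. It is non-positive, so it extends subharmonically across $0$. By Proposition~\ref{prop:absorb} it is at most $\log\vartheta$ on $|t|=\tanh R$, and hence inside this circle. Thus
\[
\tanh\dist(\sigma^{N_1}\tau,\star)\le\vartheta\tanh\dist(\tau,\star)\quad\text{whenever }\dist(\tau,\star)\le R.
\]
Iterate this $\lceil2e^{2(r+1)}\rceil$ times. As $e^{-2}<\frac17$ and $\tanh$ is concave, we obtain $N_2\le s^C$ such that
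\begin{equation}\label{eq:seventh}
\dist(\sigma^{N_2}\tau,\star)\le\tfrac17\dist(\tau,\star)\quad\text{whenever }\dist(\tau,\star)\le R.
\end{equation}
If $\dist(\tau,\star)>R$, apply \eqref{eq:seventh} to the point at distance $R$ from $\star$ on the geodesic to $\tau$. Since $\sigma$ does not increase distances, $\dist(\sigma^{N_2}\tau,\star)\le\dist(\tau,\star)-\frac67R$. This proves (i).

By \eqref{eq:seventh}, $d_\star\sigma^{N_2}$ has norm at most $\frac17$. So every eigenvalue of $d_\star\sigma$ satisfies $|\lambda|\le7^{-1/N_2}\le1-1/(2N_2)$, which proves (ii).
\end{proof}

\begin{remark}\label{rem:lower}
Part (i) can fail for $N=n$. Tune a quadratic centre of period $n/2\ge2$ with $z^2-1$, and let $\gamma$ surround the two post-critical points of one small Julia set. Some preimage of $\gamma$ under $f^n$ is homotopic to $\gamma$ and maps with degree four, so $\Ext_{\sigma^n\tau}(\gamma)\le4\Ext_\tau(\gamma)$. On the Teichm\"uller ray from $\star$ which pinches $\gamma$, Theorem~\ref{thm:known}(b) then gives $\dist(\sigma^n\tau,\star)\ge\dist(\tau,\star)-\log2$.
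\end{remark}

\section{Computing the centres}\label{Salg}

In this section we prove Theorem~\ref{thm:alg}. We choose the branches of the square roots by pulling back a path in moduli space, an implementation of the spider algorithm described by Jung \cite[Appendix~A]{Jung}. We may assume $n\ge3$.

Let $c$ be the required centre and $f(z)=z^2+c$. Use the coordinates $x_j=\phi(f^j(0))$, normalised by $x_n=0$ and $x_1=1$. If $\tau$ has coordinates $y$ and $\sigma\tau$ has coordinates $x$, then \eqref{eq:koch} reads $y_{j+1}=1-x_j^2/x_{n-1}^2$. Equivalently,
\begin{equation}\label{eq:sqrt}
x_j^2=\frac{1-y_{j+1}}{1-y_2},\qquad2\le j\le n-1.
\end{equation}
At $\star$ we have $c=x_2-1$. Each $x_j$ with $2\le j\le n-1$ is a holomorphic map $\T_f\to\C\setminus\{0,1\}$ with $\bigl|\log|x_j|\bigr|\le\Delta$. The hyperbolic density of $\C\setminus\{0,1\}$ is at least $1/\bigl(|z|(5+|\log|z||)\bigr)$ \cite{Hem}. Applying the Schwarz lemma on a Teichm\"uller disc gives
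\begin{equation}\label{eq:euclid}
\bigl|\log\bigl(x_j(\tau')/x_j(\tau)\bigr)\bigr|\le7(\Delta(\tau)+5)\dist(\tau,\tau')\quad\text{if }\dist(\tau,\tau')\le1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
\emph{The starting point.} Put $\omega_j=\exp(2\pi i\,2^{j-1}\theta)$ for $1\le j\le n$. These points are at least $4\cdot2^{-n}$ apart, so
\begin{equation}\label{eq:radial}
|t\omega_j-\omega_l|\ge\tfrac13\bigl(|1-t|+2^{-n}\bigr)\qquad(t\ge0,\ j\ne l).
\end{equation}
Let $W$ be the configuration $(\omega_j)$ with $\omega_1$ replaced by $0$, and let $W'$ be the one with $\omega_n$ replaced by $0$. In both, give the $j$th point the radial leg in direction $\omega_j$. Join $W$ to $W'$ by sliding the first point out to $\omega_1$ and then the last point in to $0$. This motion identifies the two marked planes and their spiders.

The map $z\mapsto z^2$ sends the $j$th leg of $W'$ onto the $(j+1)$st leg of $W$, with indices modulo $n$. Under our identification it is the standard spider map of angle $\theta$, which is Thurston equivalent to $f$ \cite{HS}. Thus $W$ and $W'$ define points $\tau$ and $\sigma\tau$ of $\T_f$, joined by an explicit path on which $\Delta\le2n$. The radial spider $S$ is isotopic to a lift of itself.

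By Lemma~\ref{lem:lift}, $\ell_\star(S)\le2\delta^{-1}N_0\log2\le n^C$. For a leg $\alpha$ of $W$, represent $\hat\alpha$ by the circle $|z|=2$, the circle of radius $2^{-n}$ about the foot of $\alpha$, and the segment of $\alpha$ between them, taken twice. The hyperbolic density is at most twice the reciprocal of the distance to $W$. So \eqref{eq:radial} and \eqref{eq:pants} give $\ell_\tau(S)\le Cn$. By Lemmas~\ref{lem:thick} and~\ref{lem:compare} and Corollary~\ref{cor:sep}, $\dist(\tau,\star)\le C\log n$.

By Theorem~\ref{thm:main}(i), \eqref{eq:euclid} and Corollary~\ref{cor:sep}, we can therefore fix $k\le n^Cm$, depending only on $n$ and $m$, such that $x_2(\sigma^k\tau)-1$ is within $2^{-m-1}$ of $c$.

\emph{The branches.} Put $D=2n+kb$ and $\eta=1/(100(D+5))$. Moving one marked point by a fraction $u\le\frac12$ of its distance to the others moves the point of $\T_f$ by at most $Cu$, as one sees from a quasiconformal map supported in a disc. By \eqref{eq:radial}, we can thus choose explicit points $\tau=\tau^{(0)},\dots,\tau^{(J)}=\sigma\tau$ on our path, with $J\le Cn/\eta$ and consecutive distances at most $\eta$.

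Define $\tau^{(l+J)}=\sigma\tau^{(l)}$ for all $l\ge0$. Consecutive distances remain at most $\eta$, and Lemma~\ref{lem:koebe}(b) gives $\Delta(\tau^{(l)})\le D$ for $l\le kJ$. By \eqref{eq:euclid}, the logarithm of each coordinate changes by less than $\frac1{10}$ from one point to the next. So the coordinates of $\tau^{(l+J)}$ are obtained from those of $\tau^{(l)}$ by \eqref{eq:sqrt}, taking each square root nearest to the corresponding coordinate of $\tau^{(l+J-1)}$. We reach $\tau^{(kJ)}=\sigma^k\tau$ after at most $nkJ$ square roots.

\emph{The precision.} All the numbers $|x_j|$ and $|1-x_j|$ with $2\le j\le n-1$ lie in $[e^{-D},e^D]$. One application of \eqref{eq:sqrt} therefore multiplies small errors by at most $e^{CD}$, and each computed point is obtained from the initial data by at most $k$ applications. Working with $C(kD+m)$ bits keeps every error below $2^{-m-10}e^{-D}$, so every branch is chosen correctly. The numbers $k$, $D$ and $J$ are polynomial in $n$ and $m$, and the initial data can be computed to this precision in polynomial time.
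\end{proof}

\section{Slow convergence in the rational case}\label{Srat}

In this section we prove Proposition~\ref{prop:rat}. For $v$ near $i$, put
\[
H_v(z)=z+\frac1z-v-\frac1v,\qquad a(v)=-\frac{v^2}{(1-v)^2},\qquad R_v=a(v)H_v.
\]
The critical points of $R_v$ are $\pm1$, and $1\mapsto v\mapsto0\mapsto\infty\mapsto\infty$. Write $w_j=R_v^j(-1)$. The map $R_i(z)=\frac i2(z+1/z)$ is a Latt\`es map with post-critical set $\{\pm i,0,\infty\}$.

\begin{proof}[Proof of Proposition~\ref{prop:rat}]
\emph{The parameters.} We have $w_1=v(1+v)^2/(1-v)^2$, so
\[
w_1-\frac1v=\frac{(v^2+1)(v^2+2v-1)}{v(1-v)^2}.
\]
Hence $w_2$ has a simple zero and $w_3$ a simple pole at $v=i$. The fixed point $\infty$ has multiplier $1/a$, and $|a(i)|=\frac12$. Let $\Psi_v$ be its Poincar\'e function, which depends holomorphically on $v$ and satisfies
\[
R_v(\Psi_v(\zeta))=\Psi_v(\zeta/a),\qquad1/\Psi_v(\zeta)=\zeta+O(\zeta^2).
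\]
Then $w_3=\Psi_v(\zeta(v))$, where $\zeta(v)$ has a simple zero at $i$. The point $-1$ is neither exceptional nor post-critical for $R_i$, so there is a holomorphic function $\zeta_*$ near $i$ with $\Psi_v(\zeta_*(v))=-1$.

For large $k$, Rouch\'e's theorem gives a solution $v=v_k$ of $\zeta(v)=a(v)^{k-3}\zeta_*(v)$ with $v_k-i=O(2^{-k})$. Put $h_k=R_{v_k}$. For this map,
\begin{equation}\label{eq:orbit}
w_1=-i+O(2^{-k}),\qquad w_2=O(2^{-k}),\qquad w_j=\Psi_v\bigl(a^{k-j}\zeta_*(v)\bigr)\quad(3\le j\le k).
\end{equation}
So $w_k=-1$, while $w_j$ is close to $-i$, $0$ or $\infty$ for $1\le j\le k/2$. Thus the critical point $-1$ has exact period $k$. In particular $h_k$ is not a Latt\`es map, and its post-critical set $\{v,0,\infty,w_1,\dots,w_k\}$ has $k+3$ points.

\emph{The characteristic polynomial.} Normalise configurations by fixing the marked points $0$, $\infty$ and $w_k=-1$, and use $(v,w_1,\dots,w_{k-1})$ as coordinates. The quadratic map from the configuration of $\sigma_{h_k}\tau$ to that of $\tau$ has poles at $0$ and $\infty$, a critical point at $-1$ and a zero at $v$. It is therefore a multiple of $H_v$, and it sends $w_{k-1}$ to $-1$. So the inverse map on moduli is
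\[
g(v,w_1,\dots,w_{k-1})=-\frac1{H_v(w_{k-1})}\bigl(H_v(1),H_v(-1),H_v(w_1),\dots,H_v(w_{k-2})\bigr).
\]
It is regular at the fixed point. By the chain rule, as in \cite{BK}, the eigenvalues of $Dg$ there are the reciprocals of the Thurston eigenvalues.

Use the logarithmic variations $\xi=\dot v/v$ and $\xi_j=\dot w_j/w_j$, with $w_0=-1$ and $\xi_0=\xi_k=0$. Put
\[
u_j=\frac{w_j-1/w_j}{H_v(w_j)},\qquad\beta_j=-\frac{v-1/v}{H_v(w_j)},\qquad\beta=-\frac{v-1/v}{H_v(1)}.
\]
Then $Dg$ is given by $\xi'=\kappa+\beta\xi$ and $\xi_{j+1}'=\kappa+u_j\xi_j+\beta_j\xi$ for $0\le j<k$, where $\kappa$ is determined by $\xi_k'=0$. So $\mu\ne0$ is an eigenvalue, with $\xi=1$, provided that the recursion $\mu\xi_{j+1}=u_j\xi_j+\mu-\beta+\beta_j$ leads from $\xi_0=0$ to $\xi_k=0$. Since $u_j\ne0$ for $1\le j<k$, this happens exactly when
\[
\chi(\mu):=\sum_{j=0}^{k-1}\frac{\mu^j(\mu-\beta+\beta_j)}{u_1\cdots u_j}=0.
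\]

\emph{Locating a root.} Let $|\mu|\le1+1/k$. Up to $O(2^{-k})$ we have $\beta=-i$ and $\beta_0=i$, so the term $j=0$ is $\mu+2i+O(2^{-k})$. Both $u_1$ and $\beta_1$ degenerate, but
\[
\frac1{u_1}=O(2^{-k}),\qquad\frac{\beta_1}{u_1}=-\frac{v-1/v}{w_1-1/w_1}=1+O(2^{-k}).
\]
So the term $j=1$ is $\mu+O(2^{-k})$.

Next, $u_2\to-1$ and $\beta_2\to0$. For $3\le j<k$, \eqref{eq:orbit} gives $u_j=1+O(0.6^{k-j})$ and $\beta_j=O(1)$ once $k-j$ exceeds a constant. For each of the boundedly many remaining values of $k-j$, the point $w_j$ converges to an iterated preimage of $-1$ under $R_i$. This limit is neither critical nor post-critical, so $u_j$ and $\beta_j$ have finite non-zero limits. The products $u_2\cdots u_j$ are therefore bounded away from zero, and every term with $j\ge2$ is $O(2^{-k})$. Altogether,
\[
\chi(\mu)=2(\mu+i)+O(k2^{-k}).
\]
By Rouch\'e's theorem, $\chi$ has a root $\mu=-i+O(k2^{-k})$. Then $\lambda=1/\mu$ is the required eigenvalue.
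\end{proof}

\end{document}
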